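# Linear mixing, single-vacancy convergence and cutoff for supercritical kinetically constrained models at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every supercritical kinetically constrained model mixes in linear time, in every dimension and at every vacancy density $q\in(0,1)$. For the Fredrickson–Andersen one-spin facilitated model (FA-1f) on $\mathbb Z^d$, we prove exponential convergence to equilibrium from any configuration containing a vacancy, and we classify the stationary measures. In dimension one we prove that the front has a velocity and that cutoff occurs. These results also hold for every $q$, and they settle conjectures stated by Martinelli, Shapira and Toninelli. The proofs use chains of self-copying droplets to control the flux of entropy across a surface.

## 1. Introduction

### 1.1 Setting

Each site of $\mathbb Z^d$ is vacant (0) or occupied (1). Fix $q\in(0,1)$, put $p=1-q$, and let $\pi$ be the product measure with vacancy density $q$. Write $|x|$ for the sup norm and $B_r=\{x\in\mathbb Z^d:|x|\le r\}$.

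An *update family* $\mathcal U$ is a finite nonempty collection of finite nonempty subsets of $\mathbb Z^d\setminus\{0\}$, called rules. Let $\rho$ be the largest norm of an element of a rule. Put $c_x(\eta)=1$ if $x+X$ is entirely vacant for some $X\in\mathcal U$, and $c_x(\eta)=0$ otherwise.

In the kinetically constrained model (KCM) on $V\subset\mathbb Z^d$, the spins outside $V$ are frozen and form the boundary condition. Each $x\in V$ has a rate-one Poisson clock. When it rings, $\eta_x$ is resampled from $\pi$ if $c_x(\eta)=1$. The semigroup $P_t$ is reversible for $\pi$.

A direction $u$ is *unstable* if some rule lies in $\{x:x\cdot u<0\}$. The family is *supercritical* if some open hemisphere consists of unstable directions. The basic non-oriented example is FA-1f, where $c_x=1$ if and only if $x$ has a vacant nearest neighbour.

Let $Q_\Lambda$ be the Markov kernel that resamples $\Lambda\cap V$ from $\pi$. For a signed measure $\sigma$, let $\|\sigma\|$ be the total mass of $|\sigma|$. We write $H$ for relative entropy and $t_{\rm mix}(\varepsilon)$ for the worst-case total variation mixing time. Unless stated otherwise, $c,C>0$ depend only on $d,q,\mathcal U$ and may change from line to line.

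### 1.2 Previous results

*Mixing times.* It is conjectured that a KCM in its ergodic regime mixes in time of order $n$ on a cube of side $n$ with vacant boundary [11, Conjecture 7.30]. This was proved for the East model by Chleboun, Faggionato and Martinelli [7], and for general families with $q$ close to 1 by Hartarsky and F. Toninelli [12]. Chleboun [6] recently proved it throughout the ergodic regime for *oriented* families, whose rules all lie in one open half-space. Lin and Smith [14] then obtained cutoff for the North-East model. Without orientation the problem was open at small $q$, even for FA-1f in $d\ge2$ [18, §1.1].

*Convergence of FA-1f.* Blondel, Cancrini, Martinelli, Roberto and Toninelli [3] proved convergence for $q>1/2$ from initial laws with enough vacancies. Their rate is exponential for $d=1$ and stretched exponential for $d\ge2$. Exponential rates for $q$ close to 1 are due to Mountford and Valle [20], to Marêché [16] for supercritical families, and to [12] in general.

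Martinelli, Shapira and Toninelli [18, Conjectures 1 and 2] conjecture, on $\mathbb Z$, convergence for every $q$ as soon as one vacancy is present, and an exponential rate under a tail condition. Głuchowski and Menz [10] list the first conjecture as open in November 2026. The stationary measures were classified for $d=1$, and for $d\ge2$ under translation invariance [18].

*Front and cutoff.* For FA-1f on $\mathbb Z$, the front velocity (Blondel, Deshayes and Toninelli [4]) and cutoff (Ertul [8]) were known for $q$ above a threshold of about $0.76$. Cutoff for every $q$ is conjectured in [18, §1.1].

### 1.3 New results

All statements hold for **every** $q\in(0,1)$.

**Theorem 1.** Let $d\ge1$ and let $\mathcal U$ be supercritical. For every finite $V$ with vacant boundary condition and every initial law $\mu$,
$$H(\mu P_t\,|\,\pi)\le C|V|\,e^{C\operatorname{diam}V-ct}.$$
On $V=\{1,\dots,n\}^d$ we have $cn\le t_{\rm mix}(\varepsilon)\le Cn$ for every $\varepsilon\in(0,1)$ and all large $n$.

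For FA-1f we let $V$ be a *box*, that is, a product of finite or infinite intervals, with any boundary condition. Let $\bar V$ consist of $V$ and its nearest neighbours. In this setting a *vacancy* means a vacant site of $\bar V$, and $\Omega^*$ is the set of configurations having a vacancy. The system is *closed* if $V$ is finite and $\bar V\setminus V$ is entirely occupied.

**Theorem 2.** Consider FA-1f in dimension $d\ge1$.

(a) There are $c_*,C>0$, depending only on $d$ and $q$, with the following property. If the system is not closed, $x\in V$, and $\eta$ has a vacancy in $x+B_{c_*t}$, then
$$\big\|\delta_\eta P_t\,(I-Q_{x+B_{c_*t}})\big\|\le Ce^{-c_*t}.$$

(b) On $\{1,\dots,n\}^d$ with any boundary condition, the chain on $\Omega^*$ satisfies $cn\le t_{\rm mix}(\varepsilon)\le Cn$ for every $\varepsilon\in(0,1)$ and all large $n$.

Thus one vacancy creates a linearly growing region that is in equilibrium even conditionally on everything outside it.

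**Corollary 3.** For FA-1f on $\mathbb Z^d$, any initial law $\nu$, and any $F$ depending only on the spins in $B_{c_*t}$,
$$|\nu P_tF-\pi(F)|\le\|F\|_\infty\big(Ce^{-c_*t}+2\nu(B_{c_*t}\text{ has no vacancy})\big).$$
Hence Conjectures 1 and 2 of [18] hold, in every dimension. Every stationary measure is a mixture of $\pi$ and the point mass on the fully occupied configuration.

The bound is immediate from Theorem 2(a). For the last claim, apply it to the restriction of a stationary measure to $\Omega^*$, which is again stationary.

**Theorem 4.** Consider FA-1f with $d=1$. There is $v=v(q)>0$ such that the following hold.

(a) Let $V$ be $\mathbb Z$, or a half-line $\{j+1,j+2,\dots\}$ with vacant boundary. From any configuration with a rightmost vacancy, the position $X_t$ of the rightmost vacancy satisfies
$$\mathbb E\sup_{s\le t}|X_s-X_0-vs|^2\le C(1+t).$$

(b) On $\{1,\dots,n\}$ with vacant boundary, $t_{\rm mix}(\varepsilon)=\dfrac n{2v}+O_{q,\varepsilon}(\sqrt n)$ for every $\varepsilon\in(0,1)$.

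We do not treat critical families such as FA-2f, subcritical families, or cutoff in $d\ge2$.

### 1.4 Method

Marêché [16] studies infinite systems started from a product measure. She uses the fact that in a supercritical model a finite vacant droplet can copy itself along a line, so that every site is served by a one-dimensional chain of droplets. She runs an oriented percolation along each chain, which requires $q$ close to 1.

We use such chains to prove a Poincaré inequality instead, which works for every $q$. The chains ending on a hypersurface have bounded overlap. So the unconstrained Dirichlet form *on* the surface is at most a constant times the constrained form *behind* it, however large the surface is. This is the estimate needed to absorb the entropy flux through the surface.

Estimating entropy flux goes back to Holley and Stroock [13]. For non-degenerate rates and a product stationary measure, entropy methods in all dimensions appear in Ramírez [21] and in Marcovici and Taati [15].

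## 2. Chains of droplets

Say that $\Delta$ *empties* $\Gamma$ if there is a finite list $y_1,\dots,y_m$ of sites outside $\Delta$, containing $\Gamma$, such that for each $j$ some rule $X$ satisfies $y_j+X\subset\Delta\cup\{y_1,\dots,y_{j-1}\}$.

The next lemma is the mechanism of [16, §5.1]. Droplet growth is due to Bollobás, Smith and Uzzell [5] for $d=2$; see [1] for general $d$. We include a short proof.

**Lemma 5.** If $\mathcal U$ is supercritical, there are a finite set $\Delta\ni0$ and $w\in\mathbb Z^d\setminus\{0\}$ such that the sets $\Delta+kw$, $k\in\mathbb Z$, are disjoint, and $\Delta$ empties $\bigcup_{j=1}^k(\Delta+jw)$ for every $k\ge1$.

*Proof.* The vectors $u$ for which every rule contains some $x$ with $x\cdot u\ge0$ form a finite union of rational polyhedral cones. Its polar cone is rational polyhedral, and is nonzero by supercriticality. So there is $w\in\mathbb Z^d\setminus\{0\}$ such that every $u$ with $u\cdot w>0$ is unstable.

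Let $N$ consist of the elements of all rules and the coordinate vectors. Consider the full-dimensional polytope
$$Z=z+\sum_{x\in N}[-x,x].$$
Choose $z\in\mathbb R^d$ so that $0\in Z$ and no line $y+\mathbb Rw$, $y\in\mathbb Z^d$, meets a face of dimension at most $d-2$. The second condition excludes only a null set of $z$. Put $\Delta=Z\cap\mathbb Z^d$.

Let $y\notin\Delta$ be a lattice point of $Z+[0,k]w$, and let $s(y)\in(0,k]$ be the least $s$ with $y\in Z+sw$. Then $y'=y-s(y)w$ lies in the relative interior of a facet whose outer normal $u$ satisfies $u\cdot w>0$. Choose a rule $X$ with $x\cdot u<0$ for all $x\in X$.

Fix $x\in X$. Since $y'$ maximises the scalar product with $u$ over $Z$, its summand from $[-x,x]$ is $-x$. Hence $y'+2x\in Z$. Also $y'+\epsilon x$ is interior to $Z$ for small $\epsilon>0$, so $y'+x$ is interior by convexity. Therefore $y+x$ lies in $Z+[0,k]w$, and either $y+x\in\Delta$ or $s(y+x)<s(y)$.

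Listing the sites $y$ by increasing $s(y)$ proves the emptying property. Replacing $w$ by a large multiple makes the translates disjoint. ∎

Write $\operatorname{Var}_\Lambda h=Q_\Lambda h^2-(Q_\Lambda h)^2$. Let $\nabla_xh$ be the value of $h$ with $\eta_x=1$ minus its value with $\eta_x=0$, so that $\operatorname{Var}_xh=pq(\nabla_xh)^2$.

**Lemma 6.** Let $\mathcal U$ be supercritical. There are $A,b<\infty$ such that, for every finite $V$ with vacant boundary, every $x\in V$ and every function $h$,
$$\pi(\operatorname{Var}_xh)\le A\sum_{y\in T_x\cap V}\pi(c_y\operatorname{Var}_yh),\qquad T_x=\bigcup_{k\ge0}(x-kw+B_b).$$

The proof follows the equilibrium techniques of [17, 19].

*Proof.* Choose $\ell$ with $(1-q^{|\Delta|})^\ell\le1/8$. Define disjoint blocks
$$\Gamma_i=\bigcup_{(n-i)\ell\le k<(n-i+1)\ell}(x+\Delta-kw),\qquad 1\le i\le n,$$
with $n$ so large that $\Gamma_1\cap V=\emptyset$. Note that $x\in\Gamma_n$. Let $F_i$ be the event that one of the $\ell$ translates forming $\Gamma_i$ is entirely vacant. Since the boundary is vacant, $\pi(F_i^c)\le1/8$.

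Put $h_0=h$, $h_i=Q_{\Gamma_i}h_{i-1}$ and $a_i=\pi(\operatorname{Var}_{\Gamma_i}h_{i-1})$. Then $a_1=0$ and
$$\pi(\operatorname{Var}_xh)\le\pi(\operatorname{Var}_{\cup_i\Gamma_i}h)=\sum_ia_i.$$
For $i\ge2$ let $g=h_{i-2}-Q_{\Gamma_i}h_{i-2}$. Splitting $g$ according to $F_{i-1}$ and using Cauchy–Schwarz,
$$a_i=\pi\big((Q_{\Gamma_{i-1}}g)^2\big)\le2\pi(1_{F_{i-1}}g^2)+\tfrac14\pi(g^2).$$
Jensen's inequality gives $\pi(1_{F_{i-1}}g^2)\le\pi(1_{F_{i-1}}\operatorname{Var}_{\Gamma_i}h)$. Also $\pi(g^2)\le\pi(\operatorname{Var}_{\Gamma_{i-1}\cup\Gamma_i}h_{i-2})=a_{i-1}+a_i$. Summing over $i$ yields
$$\pi(\operatorname{Var}_xh)\le4\sum_{i\ge2}\pi(1_{F_{i-1}}\operatorname{Var}_{\Gamma_i}h).\tag{1}$$

Let $\Delta'$ be one of the translates forming $\Gamma_{i-1}$. It empties $\Gamma_i$ through a translate $y_1,\dots,y_m$ of the list given by Lemma 5 for $k=2\ell$. Delete from this list the sites outside $V$, which are already vacant. Let $\eta^j$ be $\eta$ with $y_1,\dots,y_j$ made vacant.

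The configuration $\eta^m$ does not depend on the spins in $\Gamma_i$. If $\Delta'$ is vacant in $\eta$, then $c_{y_j}(\eta^j)=1$ for all $j$. The image of $\pi$ under $\eta\mapsto\eta^j$ is at most $q^{-m}\pi$. Therefore
$$\pi(1_{\Delta'\text{ vacant}}\operatorname{Var}_{\Gamma_i}h)\le\pi\big(1_{\Delta'\text{ vacant}}(h(\eta)-h(\eta^m))^2\big)\le\frac{m}{pq^{m+1}}\sum_j\pi(c_{y_j}\operatorname{Var}_{y_j}h).$$
All these lists lie in $T_x$ for a suitable $b$, and each site belongs to a bounded number of them. Substituting in (1) proves the lemma. ∎

The case $d=1$, $\mathcal U=\{\{-1\}\}$ is the following inequality on $\{1,\dots,n\}$, with $\eta_0=0$ and $A_0=A_0(q)$:
$$\pi(\operatorname{Var}_nh)\le A_0\sum_{i=1}^n\pi(1_{\eta_{i-1}=0}\operatorname{Var}_ih).\tag{2}$$

## 3. Entropy flux

In this section $V$ is finite, while $\mathcal U$ and the boundary condition are arbitrary. Let $f=f_t$ be the density of $\mu_t=\mu P_t$ with respect to $\pi$. We assume $f>0$. In the applications this is achieved by replacing $\mu$ with $(1-\epsilon)\mu+\epsilon\pi$ and letting $\epsilon\to0$ in the final bound.

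For $\Lambda\subset V$ and $x\in V$ define
$$G_\Lambda=H(\mu_t\,|\,\mu_tQ_\Lambda)=\pi\Big(f\log\frac f{Q_\Lambda f}\Big),$$
$$e_x=pq\,\pi(c_x\nabla_xf\,\nabla_x\log f),\qquad u_x=\pi(\operatorname{Var}_x\sqrt f).$$
Since $(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$, we have $\pi(c_x\operatorname{Var}_x\sqrt f)\le e_x$. Both of these functions of $(a,b)$ are jointly convex. In particular, replacing $f$ by $Q_\Lambda f$ does not increase $u_x$.

We use three standard facts. First,
$$\tfrac12\|\mu_t(I-Q_\Lambda)\|^2\le G_\Lambda\le C|\Lambda|,\tag{3}$$
by Pinsker's inequality and $f\le\min(p,q)^{-|\Lambda|}Q_\Lambda f$. Second, by data processing, $G_\Lambda$ is at least the entropy of the marginal of $\mu_t$ on $\Lambda$ relative to $\pi$. Third, with $C_0=C_0(q)$,
$$0\le G_{\Lambda'}-G_\Lambda\le C_0\sum_{x\in\Lambda'\setminus\Lambda}u_x\qquad(\Lambda\subset\Lambda').\tag{4}$$
To see (4), add one site at a time. With $g=Q_\Lambda f$, the increment is $\pi(g\log(g/Q_xg))$. The two-point logarithmic Sobolev inequality bounds it by $C_0\pi(\operatorname{Var}_x\sqrt g)\le C_0u_x$.

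Let $\partial\Lambda$ be the set of sites of $V\setminus\Lambda$ within distance $\rho$ of $\Lambda$.

**Lemma 7.** For every $K\ge2$,
$$\frac d{dt}G_\Lambda\le-\sum_{x\in\Lambda}e_x+\sum_{x\in\partial\Lambda}\Big(Ke_x+\frac{u_x}K\Big).$$

*Proof.* Put $g=Q_\Lambda f$, so that $G_\Lambda=\pi(f\log f)-\pi(g\log g)$. By reversibility,
$$\frac d{dt}G_\Lambda=\sum_{x\in V}(j_x-e_x),\qquad j_x=pq\,\pi(c_x\nabla_xf\,\nabla_x\log g).$$
If $x\in\Lambda$, then $j_x=0$. If $x\notin\Lambda\cup\partial\Lambda$, then $c_x$ does not depend on the spins in $\Lambda$, so $j_x=pq\,\pi(c_x\nabla_xg\,\nabla_x\log g)\le e_x$ by convexity.

Let $x\in\partial\Lambda$. Let $a,b$ be the values of $f$, and $\bar a,\bar b$ those of $g$, at two configurations differing only at $x$. Label them so that $\lambda=\log(\bar a/\bar b)\ge0$, with a labelling that does not depend on the spins in $\Lambda$. With $s=\log(a/b)$, we claim that
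$$(a-b)(\lambda-Ks)\le\frac{b\,e^{\lambda/2}\lambda^2}{4K}.\tag{5}$$
The left side is nonpositive unless $0<s<\lambda/K$. In that range $a-b\le bse^s\le bse^{\lambda/2}$ and $s(\lambda-Ks)\le\lambda^2/(4K)$. This proves (5).

Multiply the left side of (5) by $c_x\in\{0,1\}$ and average over the spins in $\Lambda$. On the right, $b$ becomes $\bar b$, and
$$\bar b\,e^{\lambda/2}\frac{\lambda^2}4=\sqrt{\bar a\bar b}\,\frac{\lambda^2}4\le4\sqrt{\bar a\bar b}\,\sinh^2\frac\lambda4=\big(\sqrt{\bar a}-\sqrt{\bar b}\big)^2.$$
Multiplying by $pq$ and averaging over the remaining spins gives $j_x-Ke_x\le\pi(\operatorname{Var}_x\sqrt g)/K\le u_x/K$. ∎

Now let $\Lambda_0\subset\Lambda_1\subset\cdots$ be subsets of $V$ with $\partial\Lambda_r\subset\Lambda_{r+1}$. Put
$$S_r=\Lambda_r\setminus\Lambda_{r-1},\qquad G_r=G_{\Lambda_r},\qquad E_r=\sum_{x\in\Lambda_r}e_x,\qquad U_r=\sum_{x\in S_r}u_x.$$
Lemma 7 gives $\frac d{dt}G_r\le-E_r+K(E_{r+1}-E_r)+U_{r+1}/K$.

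Define $\theta$ by $\theta^{-1}=1+1/(4K)$. For a nonnegative sequence $(a_r)$ write $\hat a_k=\sum_{j\ge0}\theta^ja_{k+j}$. Then $\hat a_{k+1}\le\theta^{-1}\hat a_k\le2\hat a_k$. In particular $K(\hat E_{k+1}-\hat E_k)\le\hat E_k/4$. Summing the differential inequality and (4) with these weights gives
$$\frac d{dt}\hat G_k\le-\frac34\hat E_k+\frac1K\hat U_{k+1},\qquad\hat G_{k+1}-\hat G_k\le C_0\hat U_{k+1}.\tag{6}$$

## 4. Proof of Theorem 1

Take $w,b$ from Section 2 and put $J=\max(\rho,b)\|w\|_1$. Let
$$\Lambda_r=\{x\in V:x\cdot w<\min_{y\in V}y\cdot w+rJ\}.$$
Then $\Lambda_0=\emptyset$, $\partial\Lambda_r\subset\Lambda_{r+1}$, and $\Lambda_N=V$ for some $N\le C(1+\operatorname{diam}V)$.

For $x\in S_r$ we have $T_x\cap V\subset\Lambda_{r+1}$. A given $y$ lies in $T_x$ for a bounded number of $x\in S_r$: such an $x$ belongs to $y+kw+B_b$ for some $k$, and $x\cdot w$ is confined to an interval of length $J$. Lemma 6 with $h=\sqrt f$ therefore gives
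$$U_r\le A_1E_{r+1},$$
with $A_1$ independent of $V$ and $r$. Hence $\hat U_1\le A_1\hat E_2\le4A_1\hat E_0$.

Choose $K=\max(2,16A_1)$. Since $G_0=0$, we have $\hat G_1=\theta^{-1}\hat G_0$. So (6) gives
$$\frac d{dt}\hat G_0\le-\frac12\hat E_0,\qquad\frac{\hat G_0}{4K}\le4C_0A_1\hat E_0.$$
Thus $\hat G_0(t)\le e^{-ct}\hat G_0(0)\le C|V|e^{-ct}$. Finally $H(\mu_t|\pi)=G_N\le\theta^{-N}\hat G_0$. This proves the entropy bound, and Pinsker's inequality gives $t_{\rm mix}(\varepsilon)\le Cn$.

The lower bound is the usual backward path argument. Suppose all sites within distance $k\rho$ of $x$ are initially occupied. When a site first becomes vacant, some site within distance $\rho$ is already vacant. So if $x$ becomes vacant by time $t$, there is a path of $k$ distinct sites starting at $x$, with steps of length at most $\rho$, whose clocks ring in reverse order before $t$. This has probability at most $((2\rho+1)^dt)^k/k!$.

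Start from the fully occupied cube, and take $k=\lfloor n/(5\rho)\rfloor$ and $t=cn$ with $c$ small. With probability tending to 1, the set $[n/4,3n/4]^d$ is still fully occupied at time $t$. The equilibrium probability of this event tends to 0. ∎

## 5. Proof of Theorem 2

From now on the model is FA-1f and $V$ is a box. By translation we assume $0\in V$ and take $x=0$ in Theorem 2(a). Since $(I-Q_{\Lambda'})(I-Q_\Lambda)=I-Q_\Lambda$ for $\Lambda\subset\Lambda'$, we have
$$\|\mu(I-Q_\Lambda)\|\le2\|\mu(I-Q_{\Lambda'})\|\qquad(\Lambda\subset\Lambda').\tag{7}$$

### 5.1 An equilibrium region doubles in size

**Lemma 8.** There is $\gamma=\gamma(d,q)\in(0,1]$ such that, for every integer $R\ge1$ and every law $\mu=\mu Q_{B_{2R}}$,
$$\|\mu P_t(I-Q_{B_{R+\gamma t}})\|\le Ce^{-cR}\qquad(0\le t\le3R/\gamma).$$

*Proof.* We may assume that $V$ is finite. Indeed, the norm is a supremum over local test functions, and the dynamics on $V\cap B_N$ converge locally to that on $V$. We apply Section 3 with $\Lambda_r=B_r\cap V$.

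*Step 1: bounding $U_r$.* Let $r>R$ and $x\in S_r$. Choose a face of the cube $B_r$ containing $x$. Let $I_x$ consist of the $R$ sites following $x$ along the inward normal to that face. Since $V$ is a box containing $0$, we have $I_x\subset\Lambda_r$.

Decompose according to the vacancy of $I_x$ farthest from $x$. The event that this vacancy is at $y$ does not depend on the segment from $y$ (excluded) to $x$ (included). We may therefore apply (2) on that segment with all other spins fixed. On the event that $I_x$ has no vacancy, we use $\operatorname{Var}_x\sqrt f\le Q_xf$. Summing over these disjoint events gives
$$u_x\le A_0\sum_{y\in I_x\cup\{x\}}e_y+\mu_t(I_x\text{ has no vacancy}).$$

The sets $I_x\cup\{x\}$ belonging to one face are disjoint. Let $Y$ count the segments $I_x$ of that face with no vacancy, and define $\kappa$ by $p=e^{-2\kappa}$. The entropy inequality gives
$$\kappa R\,\mu_t(Y)\le G_r+\log\pi(e^{\kappa RY})\le G_r+|S_r|e^{-\kappa R}.$$
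Summing over the $2d$ faces, we obtain a constant $A_2=A_2(d,q)\ge1$ with
$$U_r\le A_2\big(E_r+G_r/R+r^de^{-\kappa R}\big)\qquad(r>R).$$

*Step 2: moving the weights.* Take $K=8A_2$. For $R\le k\le4R+1$, Step 1 gives
$$\hat U_{k+1}\le2A_2(\hat E_k+\hat G_k/R+\epsilon_R),\qquad\epsilon_R=CR^de^{-\kappa R}.$$
Hence, by (6),
$$\frac d{dt}\hat G_k\le-\frac12\hat E_k+\frac14\Big(\frac{\hat G_k}R+\epsilon_R\Big).$$

Let $\gamma=\min(1,1/(4C_0A_2))$. Write $R+\gamma t=k+s$ with $k$ an integer and $s\in[0,1)$, and set
$$\Psi(t)=(1-s)\hat G_k(t)+s\,\hat G_{k+1}(t).$$
This function is continuous and piecewise differentiable. Both $\hat E_k$ and $\hat G_k$ are nondecreasing in $k$. Using the second inequality of (6) for the derivative of $s$, we get
$$\Psi'\le-\frac12\hat E_k+\frac14\Big(\frac\Psi R+\epsilon_R\Big)+2\gamma C_0A_2\Big(\hat E_k+\frac\Psi R+\epsilon_R\Big)\le\frac\Psi R+\epsilon_R.$$

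At time 0 we have $G_r=0$ for $r\le2R$. By (3),
$$\Psi(0)\le C\sum_{r>2R}\theta^{r-R}r^d\le Ce^{-cR}.$$
Grönwall's inequality gives $\Psi(t)\le e^{3/\gamma}(\Psi(0)+R\epsilon_R)\le Ce^{-cR}$ for $t\le3R/\gamma$. Since $G_k\le\Psi$, the lemma follows from (3). ∎

### 5.2 Seeds

For a ball $B$ centred in $V$, let $Q_B^*$ resample $B\cap V$ from $\pi$ conditioned on $B$ containing a vacancy. An *$R$-seed at $y\in V$* is a law of the form $\mu Q^*_{y+B_{2R}}$.

There are $c_1,C_1>0$ such that every $R$-seed $\nu$ at $y$ satisfies
$$\|\nu P_{3R/\gamma}(I-Q^*_{y+B_{4R}})\|\le C_1e^{-c_1R},\tag{8}$$
and, if the system is not closed,
$$\|\nu P_t(I-Q_{y+B_R})\|\le C_1e^{-c_1R}\qquad(t\le3R/\gamma).\tag{9}$$

Indeed, suppose first that $y+B_{2R}\supset\bar V$. Then $\nu$ is the stationary law $\pi^*=\pi(\cdot\,|\,\Omega^*)$, which equals $\pi$ if the system is not closed. So the left sides vanish. Otherwise $y+B_{2R}$ contains at least $2R$ sites of $V$. Replacing $Q^*$ by $Q$ on this ball or a larger one then costs at most $2p^{2R}$ in norm, and Lemma 8 and (7) apply.

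For $\eta\in\Omega^*$, let $\xi(\eta)$ be the distance from $0$ to the nearest vacancy. We need two elementary facts.

*Creating a seed.* For every $R_0$ there is $\beta=\beta(R_0,d,q)\in(0,1)$ such that, for every $\eta\in\Omega^*$,
$$\delta_\eta P_1\ge\beta\nu_0\quad\text{for some }R_0\text{-seed }\nu_0\text{ at a site }y\text{ with }|y|\le\xi(\eta).\tag{10}$$
Take for $y$ a nearest vacancy, or its neighbour in $V$ if that vacancy is frozen. Put $B=y+B_{2R_0}$. With probability bounded below, no clock at a site of $V\setminus B$ adjacent to $B$ rings in $[0,1]$. On this event the inside and the outside of $B$ evolve independently.

From any configuration with a vacancy in $B$, legal moves inside $B$ can make all of $B\cap V$ vacant. Legal moves are reversible, so all such inside configurations communicate. Up to translation there are finitely many possible shapes, adjacent boundary spins and initial inside states. This proves (10).

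*Following a vacancy.* Follow a nearest vacancy, and whenever it is filled move to a vacant neighbour, which exists because the update was legal. The number of moves by time $t$ is dominated by a Poisson variable of mean $t$. So for $0<a\le1/2$ and $W=e^{a\xi}$,
$$P_t(W^2)\le e^{(e^{2a}-1)t}W^2\le e^{4at}W^2.\tag{11}$$

### 5.3 Iterating the doubling

Fix $\eta\in\Omega^*$ and take $\nu_0,y$ from (10). The constants $R_0$ and $a$ are chosen below. Put
$$R_k=2^kR_0,\qquad t_0=1,\qquad t_{k+1}=t_k+3R_k/\gamma,$$
so that $t_{k+1}\le1+6R_k/\gamma$. Define $\sigma_0=\delta_\eta P_1-\beta\nu_0$ and
$$\nu_{k+1}=\nu_kP_{3R_k/\gamma}\,Q^*_{y+B_{4R_k}},\qquad\sigma_{k+1}=\nu_kP_{3R_k/\gamma}-\nu_{k+1}.$$
Each $\nu_k$ is an $R_k$-seed at $y$, and all these measures are carried by $\Omega^*$. For $t_j\le t<t_{j+1}$,
$$\delta_\eta P_t=\sigma_0P_{t-1}+\beta\sum_{k=1}^j\sigma_kP_{t-t_k}+\beta\nu_jP_{t-t_j}.\tag{12}$$

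Under $\nu_k$ we have $\xi\le\xi(\eta)+2R_k$. Also $|\sigma_{k+1}|\le\nu_kP_{3R_k/\gamma}+\nu_{k+1}$. Cauchy–Schwarz, (8) and (11) give
$$|\sigma_{k+1}|(W)\le\|\sigma_{k+1}\|^{1/2}\,|\sigma_{k+1}|(W^2)^{1/2}\le\sqrt{2C_1}\,e^{-c_1R_k/2+8aR_k/\gamma}\,W(\eta).$$
Let $a_0=\min(1/2,c_1\gamma/56)$. For all $a\le a_0$ it follows that
$$e^{at_{k+1}}|\sigma_{k+1}|(W)\le Ce^{-c_1R_k/4}W(\eta).$$
Fix $R_0$ so large that, for all $a\le a_0$,
$$\sum_{k\ge1}e^{at_k}|\sigma_k|(W)\le\tfrac18W(\eta).\tag{13}$$
This fixes $\beta$.

The measure $\sigma_0$ is nonnegative, has mass $1-\beta$, and is at most $\delta_\eta P_1$. By Cauchy–Schwarz and (11), $\sigma_0(W)\le(1-\beta/2)e^{2a}W(\eta)$. Fix $a\le a_0$, depending only on $a_0$ and $\beta$, so small that
$$e^a\sigma_0(W)\le(1-\beta/4)W(\eta).\tag{14}$$
Put $\alpha=a\gamma/6\le a$.

*Proof of (a).* Let $Q=Q_{B_m}$. We claim that, for $t_j\le t<t_{j+1}$,
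$$\|\nu_jP_{t-t_j}(I-Q)\|\le Ce^{a(m+\xi(\eta)-R_j)}\le Ce^{am-\alpha t}W(\eta).\tag{15}$$
If $R_j<m+\xi(\eta)$, the first inequality is trivial. Otherwise $B_m\subset y+B_{R_j}$, and it follows from (7), (9) and $a\le c_1$. The second inequality uses $t\le1+6R_j/\gamma$.

For $T<\infty$ define the finite quantity
$$M=\sup_{t\le T}\ \sup_{\eta\in\Omega^*}\frac{e^{\alpha t}\,\|\delta_\eta P_t(I-Q)\|}{W(\eta)}.$$
Every signed measure $\sigma$ on $\Omega^*$ satisfies $\|\sigma P_s(I-Q)\|\le Me^{-\alpha s}|\sigma|(W)$ for $s\le T$. Apply this to (12), and use (13), (14) and (15). Times $t<1$ contribute at most $2e^\alpha$. We obtain
$$M\le(1-\beta/4+\beta/8)M+Ce^{am}.$$
So $M\le Ce^{am}$ uniformly in $T$. That is,
$$\|\delta_\eta P_t(I-Q)\|\le Ce^{a(m+\xi(\eta))-\alpha t}.\tag{16}$$
Part (a) follows with $c_*=\min(\alpha/2,\alpha/(4a))$.

*Proof of (b).* Let $V$ be a cube of side $n$ containing $0$, so that $\bar V\subset B_n$. Repeat the argument with $m=n$ and with $Q$ the kernel that resamples the whole configuration from $\pi^*$. If $R_j\ge m+\xi(\eta)$, then $\nu_j=\pi^*$. So (15) holds whether or not the system is closed. Now (16) gives $\|\delta_\eta P_t-\pi^*\|\le Ce^{2an-\alpha t}$.

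The lower bound is proved as in Section 4, starting from a single vacancy at a corner. ∎

## 6. Proof of Theorem 4

### 6.1 The front

A *front state* is a pair $(V,\eta)$ as in Theorem 4(a). The front $X$ jumps by $+1$ at rate $q$. It jumps by $-1$ at rate $p$ when $X\in V$ and $X-1$ is vacant. Its drift is therefore
$$g=q-p\,1\{X\in V,\ \eta_{X-1}=0\}.$$
Let $F_t=P_tg$, and let $\omega(t)=\sup F_t-\inf F_t$, both taken over all front states. We will show that $\omega$ decays exponentially.

For $V\supset\{0,1,\dots\}$, let $\Theta$ be the kernel that resamples all negative sites from $\pi$ and replaces $V$ by $\mathbb Z$. The next lemma separates two regions by a site whose clock does not ring, a device also used in [2, 4, 9].

**Lemma 9.** For every law $\mu$ on such a $V$ and every integer $m\ge0$,
$$\|\mu P_1\Theta-\mu\Theta P_1\|\le2\|\mu(I-Q_{B_m})\|+4(1-e^{-1})^m.$$

*Proof.* At the cost of the first term, assume $\mu=\mu Q_{B_m}$. Use the same ring times in $[0,1]$ for both evolutions, and condition on them. Call a site *silent* if it lies outside $V$ or its clock does not ring. Let $j_-$ be the last negative silent site and $j_+$ the first nonnegative one. Both lie in $B_m$, except with probability at most $2(1-e^{-1})^m$.

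Suppose they do. The spins on $[j_+,\infty)$ evolve autonomously, with the same law in both evolutions. Under $\mu$, the spins in $(j_-,j_+)$ have law $\pi$ and are independent of the others. This remains true at time 1, because every update preserves $\pi$ for any fixed boundary spins. Under $\mu\Theta$ the same holds for $(-\infty,j_+)$.

So both conditional laws are the product of $\pi$ on $(-\infty,j_+)$ with the same law on $[j_+,\infty)$. ∎

Fix an integer $R\ge1$, and translate a given front state so that $X=-2R-1$. Suppose no clock rings at $\pm(2R+1)$ during $[0,1]$. Then $B_{2R}$ evolves independently of the rest, next to a vacancy, and nothing changes to its right. Consequently
$$\delta_\eta P_1=\beta\nu+(1-\beta)\nu',$$
where $\beta=\beta(R,q)\in(0,1)$ is a new constant and $\nu,\nu'$ are laws on front states. Here $\nu=\nu Q_{B_{2R}}$, and under $\nu$ the site $-2R-1$ is vacant and all sites beyond $2R$ are occupied. In particular, $\nu\Theta$ does not depend on the front state we started from.

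Define, with the supremum taken over starting front states,
$$\epsilon_k=\sup\|\nu P_{k+1}\Theta-\nu P_k\Theta P_1\|.$$
We have $\nu(B_m\text{ has no vacancy})\le p^m$ for every integer $m\ge0$. So Theorem 2(a) and Lemma 9 give $\epsilon_k\le Ce^{-ck}$, uniformly in $R$. For fixed $k$, Lemmas 8 and 9 give $\epsilon_k\to0$ as $R\to\infty$. We can therefore fix $R$ with $\sum_k\epsilon_k\le1/4$.

By telescoping,
$$\nu P_n\Theta g-\nu\Theta F_n=\sum_{k<n}(\nu P_{k+1}\Theta-\nu P_k\Theta P_1)F_{n-1-k}.$$
Each signed measure on the right has total mass zero, so the sum is at most $\sum_{k<n}\epsilon_k\,\omega(n-1-k)$ in absolute value. The kernel $\Theta$ does not affect $g$ when $X\ge1$. So Theorem 2(a) also gives
$$|\nu F_n-\nu P_n\Theta g|\le\nu P_n(X\le0)\le Ce^{-cn}.$$
Comparing two starting states, we conclude that
$$\omega(n+1)\le(1-\beta)\,\omega(n)+2\beta\sum_{k<n}\epsilon_k\,\omega(n-1-k)+Ce^{-cn}.$$
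For small $c'\in(0,c)$ we have $(1-\beta)e^{c'}+2\beta\sum_k\epsilon_ke^{c'(k+2)}<1$. Induction then gives $\omega(n)\le Ce^{-c'n}$.

Since $F_{t+s}=P_sF_t$, the intervals $[\inf F_t,\sup F_t]$ are nested. Hence there is a constant $v$ with $\sup|F_t-v|\le Ce^{-c't}$. The function $\chi=\int_0^\infty(F_t-v)\,dt$ is bounded, and
$$P_t\chi-\chi=-\int_0^t(F_s-v)\,ds=-\mathbb E(X_t-X_0-vt).$$
Thus $X_t-vt+\chi(\eta_t)$ is a martingale. Its increments over unit times have bounded second moments, because $X$ jumps at rate at most 1. Doob's inequality gives the estimate in Theorem 4(a).

Finally, Theorem 2(a) shows that $X_t\ge X_0+c_*t/2$ with probability tending to 1. Hence $v>0$. ∎

### 6.2 Cutoff

Let $V=\{1,\dots,n\}$, with $0$ and $n+1$ vacant. As in [8], we follow the two fronts of each occupied interval.

A *hole* of length $L=i'-i$ is a pair $i<i'$ of consecutive vacancies of the initial configuration $\eta$. Let $X$ be the front of the process on $\{1,2,\dots\}$ started from $\eta$ up to site $i$ and occupied beyond. Let $Y$ be the mirror-image front started at $i'$. Drive all processes by the same clocks and coins.

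Up to and including the first time $\tau$ at which $Y-X\le2$, the two sides do not interact. During that period $X$ and $Y$ are consecutive vacancies of the process on $V$. Fix $s\ge1$ and let $n\to\infty$.

*Lower bound.* Start from the fully occupied configuration, and put $T=n/(2v)-s\sqrt n$. By part (a), with probability at least $1-C/s^2$, both fronts stay within $vs\sqrt n/2$ of their linear trajectories up to time $T$. On this event, all sites at distance less than $vs\sqrt n/2$ from $n/2$ are occupied at time $T$. Under $\pi$ this has probability $o(1)$. So the total variation distance at time $T$ is at least $1-C/s^2-o(1)$.

*Upper bound.* Let $\eta$ be arbitrary. For a hole of length $L\ge\sqrt n$, put $t_L=L/(2v)+s\sqrt n$. If $\tau>t_L$, one of the two fronts deviates from its linear trajectory by at least $vs\sqrt n$ at time $t_L$. Therefore
$$\mathbb P(\tau>t_L)\le\frac{C(1+t_L)}{s^2n}\le\frac{CL}{sn}.$$

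Let $\tau_x$ be the first time at which there is a vacancy within distance $\sqrt n$ of $x$, and put $T=(n+1)/(2v)+s\sqrt n$. The hole lengths sum to $n+1$, and fronts move by unit steps. Hence
$$\mathbb P\Big(\max_{x\in V}\tau_x>T\Big)\le C/s.$$

Put $t'=\sqrt n/c_*$. Apply the strong Markov property at $\tau_x$ and Theorem 2(a). The probability that $\tau_x\le T$, but that there is no vacancy within $\sqrt n$ of $x$ at time $T+t'$, is at most $Ce^{-c\sqrt n}$. So with probability at least $1-C/s-o(1)$, the configuration at time $T+t'$ has a vacancy within $\sqrt n$ of every site.

Let $\zeta$ be such a configuration and put $\mu=\delta_\zeta P_{t'}$. Theorem 2(a) and (7) give $\|\mu(I-Q_x)\|\le Ce^{-c\sqrt n}$ for every $x\in V$. By telescoping,
$$\|\mu-\pi\|=\|\mu-\mu Q_1\cdots Q_n\|\le\sum_{x=1}^n\|\mu(I-Q_x)\|=o(1).$$
So the total variation distance at time $T+2t'$ is at most $C/s+o(1)$, uniformly in $\eta$. Taking $s$ large in terms of $\varepsilon$ in both bounds proves Theorem 4(b). ∎

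## References

1. P. Balister, B. Bollobás, R. Morris, P. Smith, *The critical length for growing a droplet*, preprint (2022).
2. O. Blondel, *Front progression in the East model*, Stochastic Process. Appl. 123 (2013).
3. O. Blondel, N. Cancrini, F. Martinelli, C. Roberto, C. Toninelli, *Fredrickson–Andersen one spin facilitated model out of equilibrium*, Markov Process. Related Fields 19 (2013).
4. O. Blondel, A. Deshayes, C. Toninelli, *Front evolution of the Fredrickson–Andersen one spin facilitated model*, Electron. J. Probab. 24 (2019).
5. B. Bollobás, P. Smith, A. Uzzell, *Monotone cellular automata in a random environment*, Combin. Probab. Comput. 24 (2015).
6. P. Chleboun, *Linear time mixing and pre-cutoff for oriented kinetically constrained models*, arXiv:2609.30585.
7. P. Chleboun, A. Faggionato, F. Martinelli, *Mixing time and local exponential ergodicity of the East-like process in $\mathbb Z^d$*, Ann. Fac. Sci. Toulouse Math. 24 (2015).
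8. A. Ertul, *Cutoff for the Fredrickson–Andersen one spin facilitated model*, ALEA 19 (2022).
9. S. Ganguly, E. Lubetzky, F. Martinelli, *Cutoff for the East process*, Comm. Math. Phys. 335 (2015).
10. M. Głuchowski, G. Menz, *Ergodicity without monotonicity: patch-positive spin systems*, arXiv:2611.17861.
11. I. Hartarsky, C. Toninelli, *Kinetically constrained models*, SpringerBriefs in Mathematical Physics 53; arXiv:2412.13634.
12. I. Hartarsky, F. L. Toninelli, *Kinetically constrained models out of equilibrium*, Probab. Math. Phys. 5 (2024).
13. R. Holley, D. Stroock, *In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state*, Comm. Math. Phys. 55 (1977).
14. N. Lin, A. Smith, *Cutoff and a limit shape for the North-East model in the open ergodic regime*, arXiv:2612.15842.
15. I. Marcovici, S. Taati, *Positive-rate PCA and IPS with stationary Bernoulli measures are rapidly forgetful*, arXiv:2605.16904.
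16. L. Marêché, *Exponential convergence to equilibrium in supercritical kinetically constrained models at high temperature*, arXiv preprint (July 2019).
17. F. Martinelli, R. Morris, C. Toninelli, *Universality results for kinetically constrained spin models in two dimensions*, Comm. Math. Phys. 369 (2019).
18. F. Martinelli, A. Shapira, C. Toninelli, *Long time behaviour of one facilitated kinetically constrained models: results and open problems*, arXiv:2510.20461.
19. F. Martinelli, C. Toninelli, *Towards a universality picture for the relaxation to equilibrium of kinetically constrained models*, Ann. Probab. 47 (2019).
20. T. Mountford, G. Valle, *Exponential convergence for the Fredrickson–Andersen one-spin facilitated model*, J. Theoret. Probab. 32 (2019).
21. A. F. Ramírez, *Uniqueness of invariant product measures for elliptic infinite dimensional diffusions and particle spin systems*, ESAIM Probab. Stat. 6 (2002).
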